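# Every closed manifold of dimension at least three carries a real-analytic ergodic flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the real-analytic version of Anosov's 1974 theorem. Every closed connected analytic manifold of dimension at least three, with any analytic volume, carries an analytic volume-preserving ergodic flow, and hence an analytic ergodic diffeomorphism. The proof combines approximation by conjugacy modulo deformation of the complex structure, due to Berger and extended by Delaporte, with a new existence theorem for analytic branched coverings.

## 1. Introduction

### Previous results

Anosov [A] proved that every closed connected manifold of dimension $n\ge3$ carries a $C^\infty$ volume-preserving ergodic flow. Brin, Feldman and Katok [BFK] obtained $C^\infty$ Bernoulli diffeomorphisms on every manifold of dimension at least two. These constructions transplant from a ball a system that is infinitely flat at the boundary, so they cannot be analytic.

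Analytic examples have been confined to special manifolds. Besides classical algebraic and hyperbolic systems, the main ones are the following.

- Gerber [G] constructed Bernoulli diffeomorphisms of surfaces.
- The Anosov–Katok method [AK] was carried out analytically on tori (see Banerjee–Kunde [BK]) and on odd spheres (Fayad–Katok [FK], Farré [Fa]). Fayad and Katok note that their argument also applies to compact Lie groups and some homogeneous spaces.
- Berger [B1, B2] and Delaporte [D1, D2] carried it out on the annulus, the disc and the 2-sphere.

Banerjee and Kunde [BK] call analytic constructions of this type on arbitrary manifolds "an intractable problem". To my knowledge, there was no dimension $n\geq 3$ in which every closed manifold was known to carry an analytic volume-preserving ergodic flow or diffeomorphism.

### New results

**Theorem A.** *Let $M$ be a closed connected real-analytic manifold of dimension $n\ge3$, orientable or not. Let $\mu$ be a probability measure on $M$ with positive analytic density. There is an analytic vector field on $M$ whose flow preserves $\mu$, is ergodic, and has zero metric entropy.*

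*For all but countably many $t$, its time-$t$ map is an ergodic analytic diffeomorphism.*

The main topological ingredient is the following.

**Theorem B.** *Every closed connected orientable analytic manifold of dimension $n\ge 3$ admits an analytic map to $S^n$ whose critical set is the image of a self-transverse immersion of a closed $(n-2)$-manifold.*

This is an analytic form of Alexander's theorem [Al] on piecewise linear branched coverings.

### Method

We use two ideas from Delaporte's paper [D2], the first of which goes back to Berger [B2].

1. By Runge approximation, an entire conjugacy can be made almost the identity on a prescribed complex zone. Cutting it off there changes the complex structure only slightly.
2. An uncontrolled set can be made harmless by placing it across the orbits rather than along them.

Here the uncontrolled set is the branch locus of a map $\pi:M\to S^n$. Divergence-free vector fields correspond to closed $(n-1)$-forms, and these pull back analytically even at the critical points of $\pi$. We run the Anosov–Katok method on the sphere and use the branch locus to connect the sheets.

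Sections 2–4 construct $\pi$. Sections 5–7 construct the flow.

**Conventions.** We write $\mathbb T=\mathbb R/\mathbb Z$. We freely use general position, Moser's theorem, and stratification of subanalytic sets. We also use the Grauert–Morrey theorem: smooth maps between analytic manifolds, and smooth sections of analytic bundles, can be approximated by analytic ones in the Whitney topology. In particular, diffeomorphic analytic manifolds are analytically diffeomorphic.

## 2. Divisors and the tangent bundle

### 2.1 The targets

Use coordinates $(z_1,z_2,y)$, with $z_j\in\mathbb C$ and $y$ a real vector. Put $t_j=|z_j|^2$. Define a manifold $N\subset\mathbb R^m$ and a polynomial $q$ as follows.

| Case | $N$ | $q$ |
|---|---|---|
| (a) $M$ orientable | $S^n\subset\mathbb C^2\times\mathbb R^{n-3}$ | $t_1t_2$ |
| (b) $M$ nonorientable, $n\ge4$ | $S^n\subset\mathbb C^2\times\mathbb R^{n-3}$ | $t_1t_2y_1$ |
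| (c) $M$ nonorientable, $n=3$ | $S^1\times S^2=\{t_1=1,\ t_2+y_1^2=1\}$ | $t_2y_1$ |

The set $N^\circ=N\cap\{q>0\}$ is connected.

In case (a), put $\hat M=M$ and ignore all equivariance conditions below. In cases (b) and (c), let $\hat M$ be the orientation cover. *Equivariant* then refers to its deck involution and to
$$\iota(z_1,z_2,y_1,y_2,\dots)=(z_1,-z_2,-y_1,y_2,\dots).$$
The involution $\iota$ reverses the orientation of $N$ and changes the sign of $q$. Its fixed set is empty or has codimension 3.

**Proposition 1.** *There is an equivariant analytic map $\pi:\hat M\to N$ whose critical set is the image of a self-transverse immersion of a closed $(n-2)$-manifold, and such that $\pi^{-1}(N^\circ)$ is connected.*

This contains Theorem B. Its proof ends in Section 4.

### 2.2 Adapted atlases

A *divisor* is a self-transverse immersion $\varphi:D\to M$ of a closed $(n-2)$-manifold, together with a locally constant function $k:D\to\{2,3,\dots\}$. Let $S_r$ be the submanifold of points with exactly $r$ preimages, and $S_{>r}=\bigcup_{j>r}S_j$.

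A chart $(z_1,\dots,z_r,y)$ onto a product of discs and a ball is *adapted* if the branches of $\varphi$ in it are exactly the sets $\{z_j=0\}$. Two adapted charts are *compatible* if, near each common point $x$, their transition has the form
$$(z,y')\longmapsto(g(y')z,\ h(y')).\tag{1}$$
Here $z$ collects the $z_j$ that vanish at $x$, and $y'$ collects all other coordinates. If $x\in S_r$, then $g$ takes values in $O(2)\wr\mathfrak S_r$. An *adapted atlas* is an atlas of compatible adapted charts.

**Lemma 2.** *Every divisor has an adapted atlas. Every maximal adapted atlas contains a subatlas with analytic transitions.*

*Proof.* We use descending induction on $r$. Suppose an atlas is given on a neighbourhood $U$ of $S_{>r}$, and choose a smaller neighbourhood $U'\Subset U$.

The normal bundle $\mathcal N_r$ of $S_r$ is locally the sum of the normal planes $V_j$ of the branches. Along $S_r\cap U$, the atlas determines:

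- a germ of retraction $p$ onto $S_r$;
- metrics on the $V_j$;
- germs of maps $z_j$ into $V_j$ that cover $p$, vanish on the $j$-th branch, and have the natural projection as normal derivative.

Extend these data along $S_r$ without changing them near $\overline{U'}$. For the $z_j$ the conditions are convex, so a partition of unity on $S_r$ suffices. We obtain a tubular neighbourhood of $S_r$. Its small local trivializations are adapted charts, compatible with each other and with the old charts restricted to $U'$. This proves the first assertion.

For the second, note that an analytic structure given near a closed subset of a smooth manifold extends to the whole manifold, after shrinking the neighbourhood. Indeed, choose any global analytic structure and approximate the identity between the two structures by an analytic diffeomorphism. Interpolate this with the identity away from the closed set, and pull back. The same argument applies to principal bundles, using sections of the bundle of isomorphisms.

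An analytic subatlas near $S_{>r}$ makes $S_r$, and the $O(2)\wr\mathfrak S_r$ frame bundle of $\mathcal N_r$, analytic near $S_{>r}$. Extend these structures over $S_r$. Then use analytic trivializations of the given tubular neighbourhood as the new charts. ∎

In an adapted chart, put
$$u=(z_1^{k_1},\dots,z_r^{k_r},y).$$
By (1), two such maps differ near $x$ by a unique germ of diffeomorphism at $u(x)$. The derivatives of these germs form a cocycle. It defines a rank $n$ bundle $E\to M$, and the maps $du$ define a homomorphism $A:TM\to E$.

### 2.3 The class of $E$

Let $V$ be a Euclidean plane bundle over a compact base. Let $V^{(k)}$ be the plane bundle associated with the endomorphism of $O(2)$ that makes $z\mapsto z^k$ equivariant. On the total space of $V$, multiplication by $z^{k-1}$ maps the pullback of $V$ to the pullback of $V^{(k)}$. It is invertible off the zero section, so it defines a compactly supported class
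$$c_k(V)\in KO_c(V).$$
The restriction of $c_k(V)$ to the zero section is $V^{(k)}-V$.

**Lemma 3.** *Let $V$ be the normal bundle of a divisor. Let $\lambda:D\to\mathbb R^l$, with $8\mid l$, be such that $(\varphi,\lambda)$ is an embedding. Its normal bundle is $V\oplus\mathbb R^l$. Under the Bott isomorphism $KO(M)\cong KO_c(M\times\mathbb R^l)$, the class $E-TM$ is the extension by zero of $c_k(V)\cdot\mathrm{Bott}$.*

*Proof.* The atlas gives an immersion $e$ of a small disc bundle of $V$ into $M$. Each $v\in e^{-1}(x)$ determines vertical planes $V_v\subset T_xM$ and $V'_v\subset E_x$. The map $A$ sends $V_v$ to $V_v'$ by $kz^{k-1}$.

By patching coordinate metrics, choose metrics for which the planes belonging to distinct $v\in e^{-1}(x)$ are orthogonal. Let $P_v$ and $P'_v$ be the orthogonal projections onto them. Take a cutoff $\chi$ on the disc bundle, equal to 1 near the zero section, and set
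$$A'=A-\sum_{v\in e^{-1}(x)}\chi(v)\,P'_vA(1-P_v).$$
The maps $A$ and $A'$ agree on $\bigoplus V_v$. They also induce the same invertible map $T_xM/\bigoplus V_v\to E_x/\bigoplus V'_v$. Where $\chi(v)=1$, we have $P'_vA'=A'P_v$.

Let $\mathcal A$ be the odd self-adjoint operator defined by $A'$ on the graded bundle $TM\oplus E$. Its kernel at $x$ is $\bigoplus_{\varphi(d)=x}(V_d\oplus V'_d)$. Choose a second cutoff $\chi'$, equal to 1 near the zero section and supported in $\{\chi=1\}$. Put
$$\Lambda_a=\sum_v\chi'(v)\lambda_a(v)(P_v\oplus P'_v),\qquad 1\le a\le l,$$
where $\lambda$ is extended constantly along fibres. These self-adjoint operators commute with each other and with $\mathcal A$.

Represent the Bott class by $\sum t_a\gamma_a$, where the $\gamma_a$ are odd anticommuting self-adjoint involutions. Using graded tensor products, set
$$\mathcal D_s=\mathcal A\,\hat\otimes\,1+\sum_a(t_a-s\Lambda_a)\,\hat\otimes\,\gamma_a,\qquad 0\le s\le 1.$$
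Then $\mathcal D_s^2=\mathcal A^2+\sum_a(t_a-s\Lambda_a)^2$. So $\mathcal D_s$ is invertible outside a fixed compact subset of $M\times\mathbb R^l$.

The operator $\mathcal D_0$ represents $(E-TM)\cdot\mathrm{Bott}$. The operator $\mathcal D_1$ is noninvertible exactly on $(\varphi,\lambda)(D)$. Near that submanifold it splits into an invertible operator and the block belonging to $V_v\oplus V'_v$. This block represents $c_k(V)\cdot\mathrm{Bott}$. ∎

For a finite complex $X$, let $\mathcal G(X)\subset KO(X)$ be the subgroup generated by the pullbacks of the classes $c_k(V)$, $k\ge2$, under stable maps $X_+\to\mathrm{Th}(V)$. Here $V$ ranges over the tautological plane bundles of real Grassmannians. The subgroups $\mathcal G(X)$ are natural for stable maps. Put
$$\kappa(\xi)=\xi-\operatorname{rk}\xi-\det\xi+1.$$

**Lemma 4.** *For every real vector bundle $\xi$ on $X$, we have $\kappa(\xi)\in\mathcal G(X)$.*

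The proof follows the pattern of Becker and Gottlieb's proof of the Adams conjecture. The statement is analogous to Deligne's induction theorem for orthogonal representations.

We use two facts about transfers [BG, KP]. Let $\varpi:Y\to X$ be a bundle with closed smooth fibre $F$ and compact Lie structure group.

- There is a stable map $\tau:X_+\to Y_+$ such that $\tau^*\varpi^*$ is multiplication by $\chi(F)$ in ordinary cohomology.
- For a finite covering, $\tau^*$ is the direct image $\operatorname{tr}$ on $KO$.

*Proof.* First let $V$ be a plane bundle on $X$. Put $V_0=1+\det V$, and $V_k=V^{(k)}$ for $k\ge1$. Restricting $c_k$ to the zero section gives $V_k\equiv V_1 \pmod{\mathcal G(X)}$ for $k\ge1$.

The characters of $O(2)$ give
$$V_{k+1}-2V_k+V_{k-1}=(V-2)V_k\qquad(k\ge1).$$
The element $V-2$ is nilpotent. Hence, for large $s$,
$$0=(V-2)^sV_s=\sum_{i=0}^{2s}(-1)^i\binom{2s}{i}V_i\equiv V_0-V_1.$$
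Thus $\kappa(V)\in\mathcal G(X)$. Applied to sums of two line bundles, this also shows that $\kappa$ is additive modulo $\mathcal G(X)$.

Fix a prime $p$, and put $\mathcal K(X)=(KO(X)/\mathcal G(X))\otimes\mathbb Z_{(p)}$. It suffices to prove that $\kappa(\xi)=0$ in $\mathcal K(X)$. After adding a trivial line, we may assume that $\xi$ has rank $2r$.

Let $P$ be a Sylow $p$-subgroup of $\mathfrak S_r$. Let $Y\to X$ be the associated bundle with fibre $O(2r)/(O(2)\wr P)$. This fibre has Euler characteristic $r!/|P|$, which is prime to $p$. By the Atiyah–Hirzebruch spectral sequence, $\tau^*\varpi^*$ is an automorphism of $KO(X)\otimes\mathbb Z_{(p)}$. It induces a surjective, hence bijective, endomorphism of the finitely generated module $\mathcal K(X)$. Therefore $\mathcal K(X)\to\mathcal K(Y)$ is injective.

On $Y$, the bundle $\xi$ is a sum of direct images of plane bundles under towers of cyclic $p$-fold coverings. It remains to show that such a covering preserves the property $\kappa=0$ in $\mathcal K$.

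Suppose $\xi'$ has this property. The virtual bundle $\kappa(\xi')$ has rank zero and trivial determinant, and so does its direct image. Hence $\kappa(\operatorname{tr}\kappa(\xi'))=\operatorname{tr}\kappa(\xi')=0$ in $\mathcal K$. By additivity, we need only show that $\kappa(\operatorname{tr}L)=0$ for line bundles $L$.

If $p=2$, then $\operatorname{tr}L$ is a plane bundle, and we are done. If $p$ is odd, then $\operatorname{tr}1$ is a sum of plane bundles and a trivial line. Moreover $L-1$ is 2-primary torsion, since it is nilpotent and $(L-1)^2=-2(L-1)$. So $\kappa(\operatorname{tr}L)=\kappa(\operatorname{tr}1)=0$ in $\mathcal K$. ∎

**Corollary 5.** *Let $L=\det TM$. There is a divisor with $E\oplus\mathbb R\cong L^{\oplus3}\oplus\mathbb R^{n-2}$.*

*Proof.* By Lemma 4, the class
$$\kappa(3L)-\kappa(TM)=3L+(n-3)-TM$$
lies in $\mathcal G(M)$. By the Pontryagin–Thom construction, it is the extension by zero of $c_k(V)\cdot\mathrm{Bott}$ for a closed submanifold $D\subset M\times\mathbb R^l$. Here $D$ has normal bundle $V\oplus\mathbb R^l$, the function $k$ is locally constant, and $8\mid l$.

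Since $\dim D<\dim M$, the multi-compression theorem [RS] gives an isotopy that makes the $l$ normal vector fields parallel to the axes of $\mathbb R^l$. The projection $D\to M$ is then an immersion with normal bundle $V$. Perturb it to be self-transverse.

Lemma 3 now gives the required isomorphism stably. Stably isomorphic bundles of rank $n+1$ over an $n$-manifold are isomorphic. ∎

## 3. A smooth branched covering

Call a map between $n$-manifolds *simply branched* if it is a local diffeomorphism except along disjoint interior $(n-2)$-spheres, near which it has the form $(z,y)\mapsto(z^2,y)$ in product tubular coordinates.

The next lemma is a smooth version of Alexander's trick of replacing a negatively oriented cell by its complement in the sphere.

**Lemma 6.** *Let $f$ be an immersion into $S^n$ of a neighbourhood of the boundary $\Sigma$ of an $n$-ball. Suppose $(f,df)$ extends over the ball as a fibrewise invertible map of tangent bundles. Then the germ of $f$ along $\Sigma$ extends to a simply branched map of the ball.*

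*Proof.* **A model.** On the slab $\mathbb R^{n-1}\times[-\frac12,\frac12]$, consider the map to $\mathbb R^n\cup\{\infty\}$ given by
$$j(y,s)=\big((1+R^{-2})y,\ (1-R^{-2})s\big),\qquad R^2=|y|^2+s^2.$$
In the variable $\zeta=|y|+is$, this is $\zeta+1/\zeta$. It is simply branched along $\{|y|=1,\ s=0\}$. It is a local diffeomorphism elsewhere, including at the origin.

The first component of $j$ has positive radial derivative when $s^2>1/8$ or $|y|>1$. So after a radial reparametrization of the slices $s=\mathrm{const}$, we may assume that
$$j(y,s)=(y,w(y,s)),\qquad \partial_sw>0,$$
outside a compact subset of the open slab. The function $\ell(y)=w(y,\frac12)-w(y,-\frac12)$ satisfies $\ell(0)=-3$.

**Moving backwards.** Let $f_0,f_1$ be germs along $\Sigma\times\{0\}$ of immersions $\Sigma\times\mathbb R\to S^n$. Write $f_0\prec f_1$ if some simply branched map of $\Sigma\times[0,1]$ has these germs, up to translation, at its two ends. This relation is transitive, and the length of the interval is immaterial.

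Let $a:\Sigma\times\mathbb R\to S^n$ be an immersion that is injective on $d_i\times\mathbb R$ for each disc $d_i$ of a finite open cover of $\Sigma$. For a function $u$ on $\Sigma$, put $a_u(y,s)=a(y,u(y)+s)$. We claim that
$$a_u\prec a_v\quad\text{for all }u,v.\tag{2}$$

By a partition of unity and transitivity, we may assume that $v>u$ outside a compact subset $C$ of one disc $d_i$. Identify $d_i$ with $\mathbb R^{n-1}$ so that $\ell<0$ on $C$. We can then choose a smooth function $\lambda>0$ on $d_i$ with $\lambda\ell<v-u$. Next choose a smooth function $c$ with
$$u<c+\lambda w(\cdot,-\tfrac12),\qquad c+\lambda w(\cdot,\tfrac12)<v.$$

Take a large closed ball $B\subset d_i$. By the disc theorem, some diffeomorphism $\Theta$ of $S^n$ agrees with $(y,w)\mapsto a(y,c(y)+\lambda(y)w)$ on any prescribed large ball of $\mathbb R^n$.

Define a map on $\Sigma\times[-1,1]$ as follows. On $B\times[-\frac12,\frac12]$, use $\Theta\circ j$. On the complement, use a map $a(y,\tilde w(y,s))$ with $\partial_s\tilde w>0$ and the required boundary germs. Such a $\tilde w$ exists because the prescribed endpoint values increase on every remaining vertical interval, and the conditions on $\tilde w$ are convex. This proves (2).

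**Conclusion.** The ball is contractible. So on a collar of $\Sigma$, the map $f$ is formally homotopic to the restriction of an embedding of the ball. By the Smale–Hirsch theorem for open manifolds, there is a regular homotopy $a^t$ of the collar from this embedding to $f$.

Fix $t$. Restrict $a^t$ to a thin collar and identify that collar with $\Sigma\times\mathbb R$, so that (2) applies. For $t'$ near $t$, the germ of $a^{t'}$ is that of $a^t\circ\psi$, where $\psi$ is a diffeomorphism supported in $\{|s|<1\}$. Thus for $t',t''$ near $t$,
$$a^{t'}\prec (a^t)_2\prec(a^t)_{-2}\prec a^{t''}.$$
By compactness, $a^0\prec a^1$. Attach the resulting cylinder to the embedded ball. ∎

**Proposition 7.** *There are a divisor on $M$, an adapted atlas, and a smooth equivariant map $\pi_0:\hat M\to N$ with the following property. In the lifted adapted charts, $\pi_0$ is locally $g\circ u$, with $g$ a local diffeomorphism.*

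*Proof.* In case (c), Berstein and Edmonds [BE] proved that $M$ is a branched covering of $S^1\times\mathbb{RP}^2$, branched over a simple closed curve. Give the covering its natural smooth structure, in which it is a fibrewise power map on tubular neighbourhoods. Use the uniqueness of smooth structures in dimension three, and pass to orientation covers.

In cases (a) and (b), start with the divisor of Corollary 5. That corollary gives a *formal solution*: an equivariant map $\nu:\hat M\to S^n$ together with an equivariant isomorphism from the lift of $E$ to $\nu^*TS^n$. Call a formal solution *holonomic* where it has the local form $(g\circ u,dg)$.

We use Gromov's relative local h-principle [EM, §7.2]. For an open diffeomorphism-invariant differential relation, a formal solution can be made holonomic near a polyhedron of positive codimension. The homotopy can be kept fixed near a subpolyhedron where the solution is already holonomic. This applies to equivariant immersions of the orientation cover into $S^n$.

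Suppose our solution is holonomic near $S_{>r}$, where $r\ge1$. Let $\mathcal N_r'$ be obtained from $\mathcal N_r$ by replacing each $V_j$ with $V_j^{(k_j)}$. Let $P:\mathcal N_r\to\mathcal N'_r$ be the power map. Near $S_r$ we have $E=P^*T\mathcal N'_r$, and the orientation covers correspond.

The restriction of our solution to $S_r$ is a formal immersion along the zero section of $\mathcal N_r'$. Near $S_{>r}$, it comes from a genuine germ of immersion. The h-principle deforms it, relative to a neighbourhood of $S_{>r}$, to a germ of immersion $g$ along the whole zero section. Pull back by $P$ and extend the homotopy. The solution is now holonomic near $S_{>r-1}$.

By induction, it becomes holonomic near $\varphi(D)$. Apply the h-principle once more, to the $(n-1)$-skeleton of a triangulation of the complement of a neighbourhood of $\varphi(D)$. The solution is then holonomic outside finitely many disjoint balls. Fill these using Lemma 6, and add the new branching spheres to the divisor with $k=2$. ∎

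## 4. Making the covering analytic

Use Lemma 2 to make the adapted atlas analytic. By the Grauert–Morrey theorem, it suffices to prove Proposition 1 for this analytic structure. We work on $\hat M$, and write $S$ for the lift of $\varphi(D)$.

An arbitrary analytic approximation of $\pi_0$ would have folds. We prevent this by preserving certain Taylor coefficients along $S$.

In an adapted chart, expand a function in the two real variables of $z_j$. Let $E_j$ take the term of degree 0. Let $T_j$ take the terms of degrees $1,\dots,k_j-1$. These operators are commuting projections, with $E_jT_j=0$. For a set $J$ of branches, put
$$E_J=\prod_{j\in J}E_j,\qquad P_J=\prod_{j\in J}(E_j+T_j).$$
By (1), the germ of $E_Jf$ at a point lying on all branches in $J$ does not depend on the chart. Viewing $\pi_0$ as a map to $\mathbb R^m$, we have $T_j\pi_0=0$.

**Lemma 8.** *The map $\pi_0$ is a $C^\infty$ limit of analytic maps $f:\hat M\to\mathbb R^m$ with $T_jf=0$ for all $j$ in all charts.*

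*Proof.* Fix a finite analytic adapted atlas $(U_a)$ and a subordinate partition of unity $(\chi_a)$. We prove by descending induction on $r$ that $\pi_0$ is a limit of analytic maps satisfying
$$T_iE_Jf=0\quad\text{whenever }|J|=r,\ i\notin J.\tag{3$_r$}$$
For large $r$ this condition is empty, and $r=0$ is the lemma.

Suppose $f$ satisfies (3$_r$), with $r\ge1$. On $U_a$, set $f_a=\prod_j(1-T_j)f$. Then $P_Jf_a=E_Jf$ whenever $|J|=r$. Also $f_a\to\pi_0$ as $f\to\pi_0$.

The differences $f_a-f_b$ therefore have components in the coherent ideal sheaf
$$\mathcal I=\bigcap_{|J|=r}\ \sum_{j\in J}(\operatorname{Re}z_j,\operatorname{Im}z_j)^{k_j}.$$
By Cartan's Theorem B for real-analytic manifolds [C], there is a global analytic map $f'$ congruent to every $f_a$ modulo $\mathcal I$. By Cartan's Theorem A, the sheaf $\mathcal I$ has finitely many global generators $h_i$. Hence
$$\sum_a\chi_af_a=f'+\sum_i c_ih_i$$
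with smooth coefficients $c_i$.

Replace the $c_i$ by sufficiently good analytic approximations. We obtain an analytic map $f''$ close to $\pi_0$, with $P_Jf''=E_Jf$ for $|J|=r$. If $|J'|=r-1$ and $i\notin J'$, then
$$T_iE_{J'}f''=T_iE_{J'}P_{J'\cup\{i\}}f''=T_iE_{J'\cup\{i\}}f=0.$$
This is (3$_{r-1}$). ∎

*Proof of Proposition 1.* Average the map $f$ of Lemma 8 to make it equivariant. Compose it with the nearest-point retraction onto $N$, and call the result $\pi$.

In a chart, divide the two $z_j$-columns of the differential by $|z_j|^{k_j-1}$, for each $j$. For $\pi_0$, the resulting matrix is bounded and uniformly injective off $S$, locally uniformly in the chart. By Taylor's formula and Lemma 8, the corresponding matrix for $\pi$ is uniformly close to it. So the critical set of $\pi$ is exactly $S$.

It follows that $\pi$ is a finite covering over $N\setminus\pi(S)$. This covering is connected, because $\pi^{-1}(\pi(S))$ has codimension at least two. In case (a), the set $N\setminus N^\circ$ also has codimension two, and we are done.

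In cases (b) and (c), fix $x_0\in N^\circ\setminus\pi(S)$. The kernel of $\pi_1(N\setminus\pi(S))\to\pi_1(N)$ is generated by lassos around the $(n-2)$-dimensional strata of $\pi(S)$. Finitely many lassos generate its image in the finite monodromy group. By general position, their tails form an embedded star $T$ with $T\cap\iota T=\varnothing$.

An isotopy supported near $T$ shrinks $T$, and hence the lassos, into $N^\circ$. Extend it equivariantly, and approximate its end by an equivariant analytic diffeomorphism $g$. Since $\pi_1(N^\circ)\to\pi_1(N)$ is onto, loops in $N^\circ$ now realize the whole monodromy group of $g\circ\pi$. Replace $\pi$ by $g\circ\pi$. ∎

We fix this map $\pi$ from now on, and lift $\mu$ to a volume form on $\hat M$.

## 5. A space of analytic flows

### 5.1 Complex action-angle coordinates

Let $Q\subset\mathbb C^m$ be the complexification of $N$. It is a quadric or a product of two quadrics. Let $\sigma$ denote complex conjugation, and put
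$$\rho(x)=|\operatorname{Im}x|^2,\qquad W_r=\{x\in Q:\rho(x)<r\}.$$
The function $\rho$ is a strictly plurisubharmonic exhaustion of $Q$.

Let $u_j,v_j$ be the holomorphic extensions of $z_j,\bar z_j$, so that $t_j=u_jv_j$. Put $I=(t_1,y)$ in cases (a) and (b), and $I=y_1$ in case (c). Define $\theta_j$ by $e^{2\pi i\theta_j}=u_j/v_j$. Then
$$G_0=(\theta_1,\theta_2,I):\ Q\cap\{q\ne0\}\longrightarrow(\mathbb C/\mathbb Z)^2\times\mathbb C^{n-2}$$
is a local biholomorphism commuting with conjugation.

It restricts to a fourfold covering $N^\circ\to\mathbb T^2\times\Delta$, where $\Delta\subset\mathbb R^{n-2}$ is bounded, open and convex. We have $q=q_0(I)$ for a real polynomial $q_0$, which is positive on $\Delta$ and zero on $\partial\Delta$.

Write $dI=dI_1\wedge\dots\wedge dI_{n-2}$. For $\alpha\in\mathbb R^2$, put
$$\omega_\alpha=(\alpha_1d\theta_1+\alpha_2d\theta_2)\wedge dI.$$
The forms $G_0^*\omega_\alpha$ and $G_0^*(d\theta_1\wedge d\theta_2\wedge dI)$ extend holomorphically to $Q$. Indeed, $dt_j\wedge dI=0$, so $d\theta_j$ may be replaced by either $du_j/(\pi iu_j)$ or $-dv_j/(\pi iv_j)$. What remains is a set of complex codimension two, which is removable. In the nonorientable cases, $\iota$ changes the sign of $G_0^*\omega_\alpha$.

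### 5.2 Deformed coordinates

Following [B2, D2], consider smooth local diffeomorphisms
$$G:\overline W_1\cap\{\operatorname{Re}q>0\}\longrightarrow(\mathbb C/\mathbb Z)^2\times\mathbb C^{n-2}$$
with the following properties.

- **(G1)** $G$ commutes with conjugation, and $G=G_0$ on $\{0<\operatorname{Re}q<\eta\}$ for some $\eta>0$.
- **(G2)** On $N^\circ$ we have $G=H\circ G_0$, where $H$ is a diffeomorphism of $\mathbb T^2\times\Delta$.

On $\{\operatorname{Re}q>0\}$, let $J_G$ be the pullback of the complex structure, and let $\beta_{G,\alpha}=G^*\omega_\alpha$. Near $\{\operatorname{Re}q=0\}$, use the standard structure and $G_0^*\omega_\alpha$. On $\{\operatorname{Re}q<0\}$, use these standard objects in case (a). In the other cases, use $\iota^*J_G$ and $-\iota^*\beta_{G,\alpha}$ there.

Then $J_G$ is an integrable complex structure on $\overline W_1$. For this structure, $\sigma$ is antiholomorphic and $\iota$ is holomorphic. The form $\beta_{G,\alpha}$ is closed, $J_G$-holomorphic, and real on $N$.

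A *datum* is a pair $(G,\Phi)$ satisfying (G1), (G2) and the following conditions.

- **(G3)** $\rho$ is strictly plurisubharmonic for $J_G$ on $\overline W_1$.
- **(G4)** For some $r\in(\frac12,1]$, the map $\Phi:(W_r,J_G)\to Q$ is an equivariant holomorphic embedding commuting with $\sigma$, and $\Phi(W_{1/2})\supset\overline W_{1/4}$.
- **(G5)** The set $U=\pi^{-1}(\Phi(N^\circ))$ is connected.

The map $\Phi$ restricts to a diffeomorphism of $N$. By Proposition 1, $(G_0,\mathrm{id})$ is a datum. Condition (G5) says that finitely many loops in $\Phi(N^\circ)\setminus\pi(S)$ have transitive monodromy. It therefore persists under small changes of $\Phi$.

For a datum and $\alpha\in\mathbb R^2$, put
$$b(G,\Phi,\alpha)=\Phi_*\beta_{G,\alpha}.$$
This is a bounded holomorphic form on $W_{1/4}$ for the *standard* complex structure. Let $\mathcal P$ be the set of these forms with $\alpha\in\mathbb Q^2\setminus\{0\}$. Let $\overline{\mathcal P}$ be its closure in the supremum norm. It is a nonempty complete metric space. It contains $b(G,\Phi,\alpha)$ for every real $\alpha$, by linearity in $\alpha$.

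For $b\in\overline{\mathcal P}$, define a vector field $X_b$ by
$$i_{X_b}\mu=\pi^*b.$$
It is analytic. It preserves $\mu$ because $b$ is closed. In the nonorientable cases, both $\mu$ and $\pi^*b$ change sign under the deck involution, so $X_b$ descends to $M$.

Let $\phi_b^t$ be its flow. For $f\in C(M)$, put
$$e_f(b)=\inf_{T>0}\Big\|\frac1T\int_0^Tf\circ\phi_b^t\,dt\Big\|_{L^1(\mu)}.$$
The function $e_f$ is upper semicontinuous on $\overline{\mathcal P}$. By subadditivity and the ergodic theorem, it is the $L^1$ norm of the conditional expectation of $f$ on the invariant $\sigma$-algebra.

### 5.3 Ergodic components

For a datum, consider the proper analytic map
$$\Pi=G\circ\Phi^{-1}\circ\pi:\ U\longrightarrow\mathbb T^2\times\Delta.$$
The set $U$ projects injectively onto a subset of $M$ of full measure. The set $Z=\Pi(S\cap U)$ is closed and subanalytic, of dimension at most $n-2$. Off $Z$, the map $\Pi$ is a connected finite covering. Its degree does not depend on the datum.

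Call $I\in\Delta$ *good for* $\Pi$ if the covering is connected over some finite bouquet of loops in $(\mathbb T^2\times\{I\})\setminus Z$. This is an open condition on $I$. Put
$$\operatorname{err}_f(\Pi)=\|(I\circ\Pi)_*(f\mu)\|_{TV}+\mu\{x\in U: I(\Pi(x))\text{ is not good}\},$$
where $\|\cdot\|_{TV}$ is total variation. We use the same definitions for $h\circ\Pi$ when $h$ is a diffeomorphism of $\mathbb T^2\times\Delta$.

**Lemma 9.** *Fix a datum.*

1. *If $\alpha\in\mathbb Q^2\setminus\{0\}$, then almost every orbit of the associated flow is periodic.*
2. *For almost every $\alpha\in\mathbb R^2$, and every continuous $f$ with $|f|\le1$,*
$$e_f(b(G,\Phi,\alpha))\le\operatorname{err}_f(\Pi).$$

*Proof.* Write $\Pi^*(d\theta_1\wedge d\theta_2\wedge dI)=j\mu$. The function $j$ is bounded, and it is nonzero off $\Pi^{-1}(Z)$. There $X_b$ equals $j$ times the lift of the constant field
$$Y_\alpha=\alpha_2\partial_{\theta_1}-\alpha_1\partial_{\theta_2}.$$

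For almost every $I$, the set $Z\cap(\mathbb T^2\times\{I\})$ is finite. So almost every $Y_\alpha$-orbit misses $Z$. Its lifts are full $X_b$-orbits, because $j$ is bounded and nonzero. This proves the first assertion. It also shows that $I\circ\Pi$ is invariant almost everywhere.

For almost every good $I$, the preimage of $(\mathbb T^2\times\{I\})\setminus Z$ is a connected finite cover of a punctured flat torus. Its completion is a compact connected translation surface. The Kerckhoff–Masur–Smillie theorem [KMS] says that the straight-line flow on such a surface is ergodic in almost every direction.

By Fubini's theorem, for almost every $\alpha$, the lifted flow is ergodic over almost every good $I$. Over good values, the conditional expectation of $f$ on invariant sets is therefore its conditional expectation given $I\circ\Pi$. Elsewhere it is bounded by 1. ∎

## 6. The perturbation step

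**Proposition 10.** *Let $b\in\mathcal P$ and $\varepsilon>0$. Let $f\in C(M)$ satisfy $|f|\le1$ and $\int f\,d\mu=0$. There are forms $b'\in\overline{\mathcal P}$ arbitrarily close to $b$ with $e_f(b')<\varepsilon$.*

Write $b=b(G,\Phi,\alpha)$, with $\alpha$ rational. Choose integer coordinates $(\psi,s)$ on $\mathbb T^2$ such that $\omega_\alpha$ is a nonzero multiple of $d\psi\wedge dI$. The orbits of $Y_\alpha$ are then the $s$-circles. Maps of the variables $(\psi,I)$ will always act trivially on $s$.

### 6.1 Placing the branch locus across the orbits

Stratify $\pi(S)$ into finitely many connected analytic submanifolds. Together with the volume form of $N$, the form $b$ defines a nonzero analytic vector field $X$ on $N$.

On each $(n-2)$-dimensional stratum, choose a point not fixed by $\iota$. Real equivariant polynomial vector fields tangent to $Q$ realize every 1-jet of a vector field on $N$ at such a point. Using their short-time flows, first move the zero set of $X$ off the chosen points. Then tilt $X$ so that it is not tangent to the strata at those points.

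This replaces $\Phi$ by $\Psi\circ\Phi$ on a slightly smaller $W_r$, where $\Psi$ is holomorphic and close to the identity. The result is a datum, and $b$ changes arbitrarily little. By analyticity, nontangency holds on a dense subset of each of these strata. We may therefore assume:

> **(T)** $Z$ is a countable union of connected analytic submanifolds $Z_i$ of dimension at most $n-2$. Each $Z_i$ of dimension $n-2$ has a point where $\partial_s$ is not tangent to it.

Translate $\psi$ so that $Z$ has codimension at least two in the wall $\mathcal W=\{\psi=0\}$. Put $B=(0,1)\times\Delta$. This is a convex domain of dimension $n-1$, and the complement of the wall is $B\times\mathbb T$.

### 6.2 Connecting the sheets

**Lemma 11.** *There is a smooth embedded arc $p:[0,1]\to B$ with the following property. For every path $p'$ sufficiently $C^0$-close to $p$, the set $(p'([0,1])\times\mathbb T)\setminus Z$ contains a path-connected set whose loops realize the whole monodromy group of $\Pi$ over $(B\times\mathbb T)\setminus Z$.*

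*Proof.* For each $Z_i$ of dimension $n-2$, take the point given by (T). Its tangent space projects to an affine hyperplane in $B$. Choose $b_0\in B$ outside these hyperplanes and outside the projection of $Z$.

Let $R:(B\setminus\{b_0\})\times\mathbb T\to S^{n-2}$ be radial projection from $b_0$. For a direction $w$, let $A_w$ be the annulus lying over the ray from $b_0$ in that direction. We include in it the circle $\{b_0\}\times\mathbb T$.

On each $(n-2)$-dimensional $Z_i$, the analytic map $R$ is somewhere a local diffeomorphism. So its critical set has dimension at most $n-3$. Decompose these critical sets, and the remaining $Z_i$, into countably many submanifolds on which $R$ has constant rank. The pieces with positive-dimensional fibres have images of dimension at most $n-4$.

Thus $Z\cap A_w$ is countable for all $w$ outside a countable union $\mathcal E$ of submanifolds of codimension at least two. The set $\mathcal E$ is empty if $n=3$. For $w\notin\mathcal E$, the set $A_w\setminus Z$ is path-connected.

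Let $\gamma$ be a loop in $(B\times\mathbb T)\setminus Z$ based at $x_0=(b_0,0)$. By general position, we may assume that $\gamma(t)\in A_{w(t)}$ for a continuous path $w$ avoiding $\mathcal E$. For each $t$, join $x_0$ to $\gamma(t)$ inside $A_{w(t)}\setminus Z$. This joining path can be varied continuously for nearby values of $t$. Subdividing the parameter interval expresses $\gamma$ as a product of loops, each contained in a single $A_w\setminus Z$.

Finitely many such loops generate the finite monodromy group. They lie over a finite star of segments issuing from $b_0$. Let $p_0$ traverse each segment out and back.

Lift each generating loop to the corresponding outgoing part of $[0,1]\times\mathbb T$. Connect successive base points by paths whose images go out to the end of a segment, avoiding $Z$, and return along the same route. We obtain a compact path-connected set $\Lambda\subset[0,1]\times\mathbb T$. Its image under $p_0\times\mathrm{id}$ misses $Z$, and its loops realize the whole monodromy group. Both properties persist under $C^0$-small changes of $p_0$.

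Finally, $p_0$ can be approximated by embedded arcs. If $\dim B\ge3$, this follows from general position. If $\dim B=2$, traverse the segments in cyclic order and go around the star. ∎

**Lemma 12.** *There is a volume-preserving diffeomorphism $h$ of $B$, isotopic to the identity by a compactly supported volume-preserving isotopy, such that $\operatorname{err}_f(h\circ\Pi)<\varepsilon$.*

*Proof.* Let $\bar f\in L^1(B)$ be the density of the image of $f\mu$ under $(\psi,I)\circ\Pi$. Choose $g\in C(\overline B)$ with $\int g=0$ and $\|\bar f-g\|_1<\varepsilon/2$.

Let $\delta>0$ be small. Choose disjoint congruent open cubes $C_1,\dots,C_L\subset B$ whose closures miss the arc $p$. Require that they fill at least a proportion $1-\delta$ of $B$, and that $g$ oscillates by at most $\delta$ on each.

Choose a compact smooth convex body $A\subset\Delta$ with $|\Delta\setminus A|<\delta$. Choose disjoint closed intervals $K_1,\dots,K_L\subset(0,1)$ of length $(1-\delta)/L$, and a further very short interval $K_0$ disjoint from them.

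For $l\ge1$, the box $K_l\times A$ has smaller volume than $C_l$. So it embeds in $C_l$ preserving volume and orientation. If $K_0$ is short enough, then $K_0\times A$ embeds in the same way in a thin tube around $p$, disjoint from the cubes. We can arrange that each segment $K_0\times\{I\}$ becomes a path to which Lemma 11 applies.

By the disc theorem and the relative Moser theorem, these embeddings extend to a diffeomorphism of $B$ of the required kind. Call it $h^{-1}$.

**Equidistribution.** The measure $(I\circ h\circ\Pi)_*(f\mu)$ has density
$$I\longmapsto\int_0^1\bar f(h^{-1}(\psi,I))\,d\psi.$$
Replacing $\bar f$ by $g$ changes its $L^1$ norm by less than $\varepsilon/2$. For $I\in A$, the integral of $g$ is, up to $O(\delta)$, a Riemann sum for the mean of $g$, which is zero. The values $I\notin A$ contribute $O(\delta)$. So the total variation is at most $\varepsilon/2+O(\delta)$.

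**Connectedness.** Put $T_I=h^{-1}(\mathbb T^2\times\{I\})$. By Sard's theorem, $T_I\cap Z$ is countable for almost every $I$. Fix such an $I\in A$, and put $\Sigma=\Pi^{-1}(T_I\setminus Z)$.

The set $T_I\setminus(Z\cup\mathcal W)$ is connected. By Lemma 11, $\Sigma$ therefore meets each component of $\Pi^{-1}((B\times\mathbb T)\setminus Z)$ in a nonempty connected set.

The set $\mathcal W\setminus Z$ is connected, and $T_I$ crosses it transversally. So $\Sigma$ crosses every component of $\Pi^{-1}(\mathcal W\setminus Z)$, and joins the components on its two sides. Since the whole covering is connected, $\Sigma$ is connected.

Thus almost every $I\in A$ is good for $h\circ\Pi$. The set $h^{-1}(\mathbb T^2\times(\Delta\setminus A))$ has volume less than $\delta$. Since $\Pi_*\mu$ is absolutely continuous, the second term of $\operatorname{err}_f$ tends to zero with $\delta$. ∎

### 6.3 Entire approximation

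The next lemma is a higher-dimensional version of the approximation theorems of [B1, D2]. Extend $h$ by the identity to $\mathbb T\times\mathbb R^{n-2}$. Choose an open convex set $B_1\Subset B$ containing the support of its isotopy. Choose $\eta_0>0$ with $q_0>3\eta_0$ on $B_1$.

**Lemma 13.** *Let $K\subset(\mathbb C/\mathbb Z)\times\mathbb C^{n-2}$ be a compact subset of $\{\operatorname{Re}q_0\le\eta_0\}$. There are holomorphic automorphisms $F_\nu$ of $(\mathbb C/\mathbb Z)\times\mathbb C^{n-2}$ such that:*

1. *each $F_\nu$ commutes with conjugation and preserves $d\psi\wedge dI$;*
2. *$F_\nu\to h$ in $C^1(\mathbb T\times\overline\Delta)$;*
3. *$F_\nu\to\mathrm{id}$ uniformly on a neighbourhood of $K$.*

*Proof.* Write $x=(\psi,I)$, and put
$$X^{ij}_a=(\partial_ja)\,\partial_i-(\partial_ia)\,\partial_j.$$
The map $h$ is a $C^1$ limit of compositions of time-one maps of divergence-free fields compactly supported in $B_1$. It suffices to treat one such field $Y$, on arbitrarily large real compact sets and on compact subsets of $\{\operatorname{Re}q_0<2\eta_0\}$.

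Since $H^{n-2}_c(B_1)=0$, we can write $Y=\sum_{i<j}X^{ij}_{a_{ij}}$, with each $a_{ij}$ compactly supported in $B_1$. On the real compact set, approximate $a_{ij}$ in $C^2$ by a real function $P_{ij}$ that is polynomial in $I$ and a trigonometric polynomial in $\psi$.

Let $c$ be a smooth function on $\mathbb R$, equal to 0 below $\frac52\eta_0$ and to 1 above $3\eta_0$. Consider the union of a long real interval and a large rectangle in $\{\operatorname{Re}w\le2\eta_0\}$, symmetric about the real axis. Its complement is connected. Apply Mergelyan's theorem there to $c''$, extended by zero on the rectangle. Then integrate twice and symmetrize. We obtain a real polynomial $\tilde c$ that is arbitrarily $C^2$-close to $c$ on the interval and arbitrarily small on the rectangle.

The entire field
$$\tilde Y=\sum_{i<j}X^{ij}_{\tilde c(q_0)P_{ij}}$$
is then $C^1$-close to $Y$ on the real compact set, and small on the complex compact set.

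Each real monomial in its potentials has the form $a_1(x_i)a_2(x_j)a_3$, where $a_3$ depends only on the other variables. If $a_1$ or $a_2$ is constant, the corresponding field is a complete shear. Otherwise $a_1$ and $a_2$ have single-valued primitives $\tilde a_1$ and $\tilde a_2$. The field is then, up to sign, the bracket of the shears $X^{ij}_{\tilde a_1a_3}$ and $X^{ij}_{\tilde a_2}$.

So $\tilde Y$ is a Lie combination of real, complete, volume-preserving holomorphic fields. By the basic lemma of Andersén–Lempert theory [Fo, §4.8], its time-one map is a locally uniform limit, wherever it is defined, of compositions of real-time flows of those fields. These compositions are the required automorphisms. ∎

### 6.4 Returning to the standard complex structure

**Lemma 14.** *Let $(G,\Phi)$ be a datum, with $\Phi$ defined on $W_r$. Let $J_\nu\to J_G$ in $C^\infty(\overline W_1)$ be integrable structures with the same symmetries. For $r'<r$ and large $\nu$, there are equivariant $J_\nu$-holomorphic embeddings $\Phi_\nu:W_{r'}\to Q$ that commute with $\sigma$ and converge to $\Phi$ in $C^\infty(\overline W_{r'})$.*

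*Proof.* Fix $r'<r''<r$. For large $\nu$, the function $\rho$ is uniformly strictly plurisubharmonic for $J_\nu$. So $(W_{r''},J_\nu)$ is Stein, with Kähler form $\Omega_\nu=i\partial_\nu\bar\partial_\nu\rho$. There is a constant $C$, independent of $\nu$, with $C\Omega_\nu+\operatorname{Ric}(\Omega_\nu)\ge\Omega_\nu$.

Under this inequality, Hörmander's theorem [De, Ch. VIII, §6] solves $\bar\partial_\nu w_\nu=\bar\partial_\nu\Phi$ componentwise, with
$$\int_{W_{r''}}|w_\nu|^2e^{-C\rho}\le\int_{W_{r''}}|\bar\partial_\nu\Phi|^2e^{-C\rho}\longrightarrow0.$$
By interior elliptic estimates, $w_\nu\to0$ in $C^\infty$ on compact subsets.

Average the holomorphic map $\Phi-w_\nu$ over the finite group of symmetries. Then compose it with the holomorphic retraction $x\mapsto x/\sqrt{\sum x_i^2}$ onto $Q$, taken on each factor in case (c). The resulting maps converge to $\Phi$, so they are eventually embeddings of $\overline W_{r'}$. ∎

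### 6.5 Proof of Proposition 10

Take $h$ from Lemma 12, and choose $0<\eta'<\min(\eta,\eta_0)$. On the compact set
$$\mathcal R=\overline W_1\cap\{\eta'/2\le\operatorname{Re}q\le\eta'\}$$
we have $G=G_0$. Apply Lemma 13 to the $(\psi,I)$-projection of $G_0(\mathcal R)$.

Let $\chi$ be a cutoff equal to 0 below $\eta'/2$ and to 1 above $\eta'$. Define
$$G_\nu=\begin{cases}G&\text{on }\{0<\operatorname{Re}q\le\eta'/2\},\\ G+\chi(\operatorname{Re}q)\,(F_\nu\circ G-G)&\text{on }\mathcal R,\\ F_\nu\circ G&\text{on }\{\operatorname{Re}q\ge\eta'\}.\end{cases}$$

**The forms converge.** On $\mathcal R$, we have $G_\nu\to G$ in $C^\infty$. So $G_\nu$ is eventually a local diffeomorphism satisfying (G1).

Off $\mathcal R$, neither the complex structure nor the form changes, because $F_\nu$ is holomorphic and preserves $\omega_\alpha$. Hence
$$J_{G_\nu}\to J_G,\qquad\beta_{G_\nu,\alpha}\to\beta_{G,\alpha}\qquad\text{in }C^\infty(\overline W_1).$$
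In particular, (G3) holds for large $\nu$.

On $N^\circ$ we have $G_\nu=h_\nu\circ G$, where $h_\nu$ is $F_\nu$ cut off by $\chi(q_0)$. The maps $h_\nu$ converge to $h$ in $C^1(\mathbb T^2\times\overline\Delta)$, and they equal the identity near the boundary. They are therefore eventually diffeomorphisms, which gives (G2).

Apply Lemma 14 with $r'>\frac12$. For large $\nu$, the pair $(G_\nu,\Phi_\nu)$ is a datum, and
$$b(G_\nu,\Phi_\nu,\alpha)\longrightarrow b.\tag{4}$$

**The error stays small.** The associated maps $\Pi_\nu$ converge to $h\circ\Pi$ in $C^1$ on compact subsets of $U$. Consequently $(\Pi_\nu)_*(f\mu)$ converges to $(h\circ\Pi)_*(f\mu)$ in total variation. To see this, approximate $f$ in $L^1$ by a continuous function with compact support in $U\setminus S$, and change variables.

Let $I$ be good for $h\circ\Pi$. Take a bouquet witnessing this, and let $\Lambda$ be the union of its translates over a small closed ball around $I$. The compact set $\Lambda$ misses $h(Z)$, and its preimage is connected.

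For large $\nu$, the set $\Lambda$ also misses the branch locus of $\Pi_\nu$. By the inverse function theorem, its preimage perturbs to a connected covering of $\Lambda$ inside $\Pi_\nu^{-1}(\Lambda)$. The degrees agree, so this is all of $\Pi_\nu^{-1}(\Lambda)$. Thus a fixed neighbourhood of $I$ is good for $\Pi_\nu$ for all large $\nu$.

By Fatou's lemma,
$$\limsup_\nu\operatorname{err}_f(\Pi_\nu)\le\operatorname{err}_f(h\circ\Pi)<\varepsilon.$$

Fix a large $\nu$. By Lemma 9, there are $\alpha'$ arbitrarily close to $\alpha$ such that $b'=b(G_\nu,\Phi_\nu,\alpha')$ satisfies $e_f(b')<\varepsilon$. By (4), $b'$ can be taken arbitrarily close to $b$. ∎

## 7. Proof of Theorem A

Choose a countable family of continuous functions $f$ with $|f|\le1$ and mean zero, whose span is dense in the mean-zero subspace of $L^1(\mu)$.

For each such $f$ and each $l\ge1$, the set $\{e_f<1/l\}$ is open in $\overline{\mathcal P}$. It is dense by Proposition 10. By Baire's theorem, all the $e_f$ vanish on a residual subset of $\overline{\mathcal P}$. For $b$ in this subset, the analytic flow $\phi_b^t$ is ergodic.

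By Pesin's entropy formula [P] and subadditivity,
$$h_\mu(\phi_b^1)=\inf_{l\ge1}\frac1l\int_M\log\|\wedge^{*} D\phi_b^l\|\,d\mu,$$
where $\wedge^*$ denotes the action on the full exterior algebra. So the entropy is upper semicontinuous on $\overline{\mathcal P}$. It vanishes on the dense set $\mathcal P$, where almost every orbit is periodic by Lemma 9. It therefore vanishes on a residual set.

Any $b$ in both residual sets gives the required flow.

Finally, the time-$t$ map of an ergodic flow, for $t\neq0$, is ergodic unless some nonzero integer multiple of $1/t$ is an eigenfrequency of the flow. There are only countably many eigenfrequencies. ∎
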